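# Special projective manifolds need not be Oka

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Schwarz lemma for holomorphic maps into almost every principally polarized abelian variety of dimension $n\ge4$. The Jacobian at the origin is bounded whenever the map omits, or is totally ramified over, a suitable subvariety of codimension two. Blowing up this subvariety gives a projective manifold of Kodaira dimension zero that is measure hyperbolic, is not dominable by $\mathbb C^n$, and fails the h-principle. Thus special manifolds need not be Oka, and neither the Oka property nor Gromov ellipticity is a birational invariant of projective manifolds. Kobayashi's conjecture on the Kobayashi–Eisenman volume also fails. We further construct a special manifold with no Oka birational model, and show that the Oka property is not open in smooth families of projective manifolds.

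## 1. Introduction

A complex manifold $Y$ is *Oka* if holomorphic maps to $Y$ from neighbourhoods of compact convex sets in $\mathbb C^N$ can be approximated on those sets by entire maps. An Oka manifold has two weaker properties [F]:

- It is *dominable*: some holomorphic map $\mathbb C^N\to Y$ is a submersion somewhere.
- It satisfies the *h-principle*: every continuous map from a Stein manifold to $Y$ is homotopic to a holomorphic map.

Gromov proved that elliptic manifolds are Oka [G]. Forstnerič and Lárusson proved the converse for projective manifolds [FL2]. Kusakabe and Matsumura extended it to weakly pseudoconvex manifolds with a positive line bundle [KM]. For projective manifolds the two notions therefore define one class, and the central problem is to identify it.

### 1.1. Previously known results

**Specialness.** Campana and Winkelmann proved that a projective manifold satisfying the h-principle is special in the sense of Campana [C]. They asked whether special manifolds satisfy the h-principle and are Oka [CW, Question 1.8].

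Recent work has supported a positive answer. K3 surfaces are Oka ([O], after [XZ]). So are rationally connected manifolds [A1] and many torus fibrations [A2]. The implication "special $\Rightarrow$ Oka" is recorded as a conjecture in December 2026 in [KH, §1].

**Blow-ups.** Blowing up finitely many points of a torus gives an Oka manifold [F, Corollary 6.4.13]; see also [BL]. Kusakabe showed that the Oka property is not a bimeromorphic invariant of noncompact manifolds [Ku]. In [KM], a blow-up destroys ellipticity, but the resulting manifold is nonprojective and still Oka.

**Deformations.** In a family of compact manifolds the Oka fibres form a $G_\delta$ set [L], which need not be closed [FL1]. Ellipticity is neither open nor closed [KM], again because of nonprojective Oka fibres. To my knowledge, both openness of the Oka property and its birational invariance for projective manifolds were unresolved.

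**Measure hyperbolicity.** Let $B\subset\mathbb C^n$ be the unit ball and let $\dim X=n$. The Kobayashi–Eisenman pseudovolume is given on $\xi\in\bigwedge^nT_xX$ by the square of
$$\Psi_X(\xi)=\inf\{|c|:\ g\colon B\to X\text{ holomorphic},\ g(0)=x,\ g_*(c\,\partial_1\wedge\dots\wedge\partial_n)=\xi\}.$$
It is positive on a Zariski open set if $X$ is of general type. Kobayashi conjectured that it vanishes on a dense Zariski open set of every other projective manifold ([Ko]; see [D, Conjecture 3.2]). This is known for surfaces [GG, MM].

### 1.2. New results

Throughout, $n\ge4$ and $V=\mathbb C^n$. For $\tau$ in the Siegel upper half-space $\mathfrak H_n$, put $\Lambda_\tau=\mathbb Z^n+\tau\mathbb Z^n$ and $A_\tau=V/\Lambda_\tau$. For a holomorphic map $F\colon B\to A_\tau$, let $J_F=\det dF$.

**Theorem A.** *For Lebesgue almost every $\tau\in\mathfrak H_n$, there are smooth subvarieties $Z_1,\dots,Z_M$ of codimension two in $A=A_\tau$, meeting transversally, and a constant $C$ with the following property. Put $Z=\bigcup Z_j$. If $F\colon B\to A$ is holomorphic and $J_F=0$ on $F^{-1}(Z)$, then*
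$$|J_F(0)|\le C.$$

In particular, $A\setminus Z$ is neither dominable nor Oka.

**Theorem B.** *Let $\pi\colon X\to A$ be obtained by blowing up $Z_1,\dots,Z_M$ in succession. This projective $n$-fold has Kodaira dimension zero and is special. However:*

1. *$\Psi_X(\xi)\ge C^{-1}|\pi_*\xi|$, so $\Psi_X$ is positive off the exceptional divisor;*
2. *$X$ is not dominable;*
3. *$X$ fails the h-principle.*

*In particular, $X$ is neither Oka nor elliptic, although $A$ is both.*

Passing to another birational model does not repair the conjecture on special manifolds.

**Theorem C.** *In every dimension at least $5$ there is a special projective manifold $Y$ such that no meromorphic map $\mathbb C^N\dashrightarrow Y$ is a submersion anywhere. No compact manifold bimeromorphic to $Y$ is Oka, and no projective manifold birational to $Y$ satisfies the h-principle.*

**Theorem D.** *For every $n\ge4$ there is a proper holomorphic submersion $\mathcal X\to S$ onto a ball, whose fibres are projective $n$-folds, such that $\{s:X_s\text{ is Oka}\}$ is a dense $G_\delta$ set of Lebesgue measure zero. Hence the Oka property, equivalently ellipticity, is neither open nor closed in families of projective manifolds.*

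Dimension three is not settled here. Neither is the variant of Kobayashi's conjecture for Yau's meromorphic pseudovolume ([Y]; see [V, Conjecture 1]), since that pseudovolume vanishes on $X$. The only recent preprint on which a proof depends is [A1], which supplies the Oka fibres in Theorem D.

### 1.3. Method

We first choose $Z$ so that every nearly straight holomorphic disc of large radius $L$ passes within $O(L^{-4/11})$ of $Z$. This uses a Diophantine property of the lattice (§2), followed by a second moment estimate and random translations (§3).

A map omitting $Z$ that stretches one direction by $L$ must then contract the other $n-1$ directions by $L^{-4/11}$. Since $4(n-1)/11>1$, its Jacobian is small. An argument modelled on Nevanlinna's lemma on the logarithmic derivative turns this local statement into Theorem A (§4).

A precursor is Winkelmann's blow-up of an abelian threefold in which all Brody curves lie in the exceptional divisor [W]. To disprove the h-principle we use the conjugate complex structure argument of [CW].

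**Notation.** $B_r\subset\mathbb C^n$ and $D_r\subset\mathbb C$ are the open ball and disc of radius $r$ about $0$. Lebesgue measure is written $|E|$. Let $V^*$ be the complex dual of $V$. For a lattice $\Lambda\subset V$, a form $k\in V^*$ and a measure $\mu$ on $V$, put
$$\Lambda^*=\{k\in V^*:\operatorname{Re}k(\Lambda)\subset\mathbb Z\},\qquad \chi_k(x)=e^{2\pi i\operatorname{Re}k(x)},\qquad \hat\mu(k)=\int\overline{\chi_k}\,d\mu .$$
Constants in $\lesssim$ and $O(\cdot)$ may depend on the lattice and on fixed auxiliary data. They never depend on the scales, curves or maps being estimated.

## 2. Holomorphic discs in a Diophantine torus

A real subspace $W\subset V^*$ is *rational* if it is spanned by elements of $\Lambda^*$. Its *height* $H(W)$ is the covolume of $\Lambda^*\cap W$ in $W$. We have $H(W)\gtrsim1$, since the exterior powers of $\Lambda^*$ are discrete. For a unit vector $v\in V$, put
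$$\theta(W,v)=\max\{|k(v)|:k\in W,\ |k|=1\}.$$
If $W$ has real codimension at most one, it meets the real plane $\mathbb C\langle\cdot,v\rangle$ nontrivially, so $\theta(W,v)=1$.

**Definition 2.1.** Put $(\eta_1,\eta_2,\eta_3,\eta_4)=(1,\frac53,3,9)$. The lattice $\Lambda$ is *Diophantine* if
$$\theta(W,v)\gtrsim H(W)^{-\eta_d}$$
for all unit vectors $v$ and all rational $W$ of real codimension $d\in\{1,2,3,4\}$.

**Lemma 2.2.** *$\Lambda_\tau$ is Diophantine for almost every $\tau$.*

*Proof.* The case $d=1$ is automatic. Restrict $\tau$ to a compact set $Q$. The maps $\phi_\tau\colon\mathbb R^{2n}\to V$, $(p,q)\mapsto p+\tau q$, are uniformly bi-Lipschitz. They identify rational subspaces of $V^*$ with rational subspaces of $(\mathbb R^{2n})^*$, and change heights by bounded factors.

Fix such a subspace $W$ of codimension $d$. Let $U\subset\mathbb R^{2n}$ be its annihilator, so $\dim U=d$. We claim that, uniformly in $W$,
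$$|\{\tau\in Q:\ \theta(W,v)\le\varepsilon\text{ for some unit }v\}|\lesssim\varepsilon^{2n-2d+1}.\tag{1}$$

We may assume that $\varepsilon$ is small. If $\theta(W,v)\le\varepsilon$, then $v$ and $iv$ lie within $\varepsilon$ of $\phi_\tau(U)$. Hence there are $u,u'\in U$ with
$$|u|=1,\qquad |u'|\lesssim1,\qquad |\phi_\tau(u')-i\phi_\tau(u)|\lesssim\varepsilon .$$
Using $\varepsilon$-nets, we may take $(u,u')$ from a set of $O(\varepsilon^{-(2d-1)})$ pairs independent of $\tau$.

Write $u'-iu=(\zeta,\xi)\in\mathbb C^n\times\mathbb C^n$. The condition becomes $|\zeta+\tau\xi|\lesssim\varepsilon$, which forces $|\xi|\gtrsim1$. The linear map $\tau\mapsto\tau\xi$ from symmetric matrices to $\mathbb C^n$ is surjective, uniformly for such $\xi$. Each pair therefore accounts for a set of $\tau$ of measure $O(\varepsilon^{2n})$. This proves (1).

There are $O(H^{2n})$ rational subspaces of $\mathbb R^{2n}$ of height at most $H$ [S]. For $n\ge4$ and $d=2,3,4$ we have $\eta_d(2n-2d+1)>2n$. By (1) and the Borel–Cantelli lemma, for almost every $\tau$ only finitely many $W$ have $\min_v\theta(W,v)<H(W)^{-\eta_d}$. By (1) again, for almost every $\tau$ all these minima are positive. ∎

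For the rest of this section, $\Lambda$ is Diophantine and $b=1/10$.

**Lemma 2.3.** *Let $0<w\le1$, $T\ge w^{-5/2}$, $|v|=1$ and $x\in V$. At most $O(T^2w^{2+b})$ points of $\Lambda$ lie within distance $w$ of the disc $x+D_Tv$.*

By covering, the same bound holds if the radius and the distance are multiplied by bounded factors.

*Proof.* Put $K=1/w$. Let $\mathcal C=\{k\in V^*:|k|\le K,\ |k(v)|\le K^{-5/2}\}$. We first show that
$$\#(\Lambda^*\cap\mathcal C)\lesssim K^{2n-4-b}.\tag{2}$$

Let $W$ be the real span of $\Lambda^*\cap\mathcal C$, and let $d$ be its codimension. If $d\ge5$, the count is $O(K^{2n-5})$, because lattice points are uniformly separated.

Otherwise we use Blichfeldt's bound [Bl]: if the lattice points in a symmetric convex body span the ambient space, their number is $O(\text{volume}/\text{covolume})$. For $d=0$ this gives $O(K^{2n-7})$. For $1\le d\le4$, slice $\mathcal C\cap W$ by lines parallel to a vector realizing $\theta(W,v)$. Since $\min(1,y)\le y^{1/\eta_d}$, we get
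$$\#(\Lambda^*\cap\mathcal C)\lesssim\frac{K^{2n-d}}{H(W)}\min\Big(1,\frac{K^{-7/2}}{\theta(W,v)}\Big)\lesssim K^{2n-d-7/(2\eta_d)}.$$
In all four cases $d+7/(2\eta_d)\ge4+b$. This proves (2).

Choose a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $B_3$ and $\hat\psi$ supported in the unit ball. Let $\mathsf S$ multiply $\mathbb Cv$ by $T$ and $v^\perp$ by $w$. By Poisson summation, the number to be estimated is at most
$$\sum_{\lambda\in\Lambda}\psi(\mathsf S^{-1}(\lambda-x))\lesssim T^2w^{2n-2}\,\#\{k\in\Lambda^*:|k\circ\mathsf S|\le1\}.$$
The last set lies in $\mathcal C$, so (2) applies. ∎

The next lemma bounds how often a curved disc returns close to itself in $V/\Lambda$. What matters is that the exponent exceeds $4$, the real codimension of $Z$.

**Lemma 2.4.** *Let $K\ge1$ and $\ell\ge K^{5/2}$. Let $\gamma(t)=x+tv+g(t)$, where $|v|=1$ and $g\colon D_{4\ell}\to v^\perp$ is holomorphic with*
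$$|g'|\le1,\qquad |g''-g''(0)|\le\tfrac12|g''(0)|.$$
*Then*
$$|\{(t,t')\in D_\ell^2:\ \operatorname{dist}(\gamma(t')-\gamma(t),\Lambda)\le1/K\}|\lesssim\ell^4K^{-4-1/30}.$$

*Proof.* Put $r=1/K$, $s=K^{-1/3}$ and $\kappa=|g''(0)|$. Cauchy's estimate gives $\kappa\le1/(4\ell)$. Let $\Delta(h,t)=\gamma(t+h)-\gamma(t)$. The difference $\Delta(h,t_1)-\Delta(h,t_2)$ equals $h(t_1-t_2)$ times an average of $g''$. Hence
$$\tfrac12\kappa|h||t_1-t_2|\le|\Delta(h,t_1)-\Delta(h,t_2)|\le\tfrac32\kappa|h||t_1-t_2|.\tag{3}$$
For $\lambda\in\Lambda$, put $h_\lambda=\langle\lambda,v\rangle$, $w_\lambda=\max(r,\kappa\ell|h_\lambda|)$, and
$$S_\lambda=\{(h,t):\ t,t+h\in D_\ell,\ |\Delta(h,t)-\lambda|\le r\},$$
$$S'_\lambda=\{(h,t):\ t,t+h\in D_{2\ell},\ |\Delta(h,t)-\lambda|\le2s\}.$$
We must show that $\sum|S_\lambda|\lesssim\ell^4r^4s^b$. Consider only those $\lambda$ with $S_\lambda\ne\emptyset$.

On $S_\lambda$ we have $|h-h_\lambda|\le r$. If $w_\lambda>r$, then $|h_\lambda|>4r$, so $\frac34|h_\lambda|\le|h|\le\frac54|h_\lambda|$. By (3), each slice of $S_\lambda$ with $h$ fixed then has diameter $O(\ell r/w_\lambda)$. This diameter bound is trivial if $w_\lambda=r$. In both cases,
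$$|S_\lambda|\lesssim\ell^2r^4/w_\lambda^2.\tag{4}$$

*Terms with $w_\lambda\le s$.* Group these according to $w/2<w_\lambda\le w$, where $w=2^{-i}s\ge r$. On $S_\lambda$ we have
$$|\lambda-h\gamma'(0)|\le r+\tfrac32\kappa\ell|h|\lesssim w,\qquad |h|<2\ell .$$
Since $\ell\ge w^{-5/2}$, Lemma 2.3 shows that the group has $O(\ell^2w^{2+b})$ members. By (4) it contributes $O(\ell^4r^4w^b)$. The sum over $w$ is $O(\ell^4r^4s^b)$.

*Terms with $w_\lambda>s$.* Fix $(h_0,t_0)\in S_\lambda$. By (3) and $|\gamma'|\le2$, the set $S'_\lambda$ contains every $(h,t)$ with
$$|h-h_0|\le s/4,\qquad |t-t_0|\le\ell s/(4w_\lambda).$$
Comparing with (4) gives $|S_\lambda|\lesssim(r/s)^4|S'_\lambda|$. It remains to prove that
$$\sum_{\lambda\in\Lambda}|S'_\lambda|\lesssim\ell^4s^{4+b}.\tag{5}$$

Cover $D_{2\ell}$ by $O(\ell^2/T^2)$ discs of radius $T=s^{-5/2}\le\ell$ centred in $D_{2\ell}$. On each of them, $\gamma$ differs from an affine map by $O(T^2/\ell)=O(s)$.

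Fix $t$, and let $t+h$ range over one of these discs. By Lemma 2.3, only $O(T^2s^{2+b})$ values of $\lambda$ can satisfy $(h,t)\in S'_\lambda$. Each of them confines $h$ to a disc of radius $2s$. Summing over the discs and integrating in $t$ gives (5). ∎

## 3. A subvariety close to every large disc

### 3.1. Construction

Let $\mathcal T$ be the compact space of triples $(v,P,W)$, where $v\in V$ is a unit vector, $P\subset V$ is a complex $2$-plane, and $W\subset V^*$ is a real subspace of codimension $4$. A germ of holomorphic immersion $z\colon(\mathbb C^{n-2},0)\to V$, with tangent space $T$ at $0$, is *adapted* to $(v,P,W)$ if:

1. $T\oplus P=V$;
2. no nonzero $k\in W$ vanishes on $T$;
3. if $0\ne k\in V^*$ vanishes on $T$ and on $v$, then $k\circ z$ has nondegenerate Hessian at $0$.

These conditions are open in the triple and in the $2$-jet of $z$.

Every triple has an adapted germ. Indeed, let $U=\{x:\operatorname{Re}k(x)=0\text{ for all }k\in W\}$, which has real dimension $4$. Condition 2 says that $T\cap U=0$. Every real subspace of dimension at least two is mapped onto $\mathbb C$ by some complex linear form. Choose $k_1$ mapping $U$ onto $\mathbb C$, and $k_2$ mapping $U\cap\ker k_1$ onto $\mathbb C$. Then $T=\ker k_1\cap\ker k_2$ satisfies condition 2. After a small perturbation, $T$ also satisfies condition 1 and $v\notin T$. Now take
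$$z(u)=\iota(u)+(u_1^2+\dots+u_{n-2}^2)\,e,$$
where $\iota\colon\mathbb C^{n-2}\to T$ is an isomorphism and $e\notin T+\mathbb Cv$.

By compactness, $\mathcal T$ is a finite union of compact sets $\mathcal T_\alpha$ such that a single germ is adapted to all triples in $\mathcal T_\alpha$.

Fix $\tau_0\in\mathfrak H_n$, and let $\Theta$ be the theta line bundle. Translate these finitely many germs to distinct points of $A_{\tau_0}$. By Serre's theorems and Bertini's theorem, for large $q$ there are sections $s_1,s_2$ of $\Theta^{2q}$ such that $(s_1,s_2)$ vanishes transversally and its zero set has the prescribed $2$-jets at these points.

Expand $s_1,s_2$ in the standard basis of theta functions, and keep the coefficients fixed as $\tau$ varies. For $\tau$ in a small neighbourhood $\mathcal U\Subset\mathfrak H_n$ of $\tau_0$, we obtain a smooth subvariety of codimension two,
$$Z^0_\tau=\{s_1=s_2=0\}\subset A_\tau .$$

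After shrinking $\mathcal U$, there are a small ball $\Omega\subset\mathbb C^{n-2}$ about $0$, a number $\varepsilon_1>0$, and uniformly bounded holomorphic maps $z_\alpha=z_{\alpha,\tau}\colon3\Omega\to V$ into the preimage of $Z^0_\tau$, with the following properties. For all $\tau\in\mathcal U$, $(v,P,W)\in\mathcal T_\alpha$ and $u\in\Omega$:

- **(P1)** The map $P\oplus\mathbb C^{n-2}\to V$, $(p,\xi)\mapsto p-dz_\alpha(u)\xi$, has an inverse of norm at most $1/\varepsilon_1$.
- **(P2)** $|d(k\circ z_\alpha)(u)|\ge\varepsilon_1|k|$ for $k\in W$.
- **(P3)** $|d(k\circ z_\alpha)(u)|+|\det\operatorname{Hess}(k\circ z_\alpha)(u)|\ge\varepsilon_1$ if $|k|=1$ and $|k(v)|\le\varepsilon_1$.

These follow from conditions 1–3 by continuity and compactness.

Let $\mu_\alpha$ be the image under $z_\alpha$ of a fixed smooth probability density compactly supported in $\Omega$. The real part of a holomorphic function with nondegenerate complex Hessian has nondegenerate real Hessian. So nonstationary and stationary phase in $2n-4$ real variables [H, §7.7] give, for $(v,P,W)\in\mathcal T_\alpha$,
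$$|\hat\mu_\alpha(k)|\le C_1(1+|k|)^{-2n-2}\qquad(k\in W),\tag{6}$$
$$|\hat\mu_\alpha(k)|\le C_1(1+|k|)^{-(n-2)}\qquad(|k(v)|\le\varepsilon_1|k|).\tag{7}$$
The constant $C_1$ is independent of the triple and of $\tau\in\mathcal U$.

Choose $\rho>0$ such that, for all $\tau\in\mathcal U$,
$$2\pi C_1\sum_{k\in\Lambda_\tau^*}|k|(1+|k|)^{-2n-2}\le\frac1{2\rho}.\tag{8}$$
Put $M_0=10^6n^2$. Call $a=(a_1,\dots,a_M)\in V^M$ *well spread* if every open ball of radius $\rho$ in $A_\tau$ contains the image of $a_j$ for at least $M_0$ indices $j$. This is an open condition on $(\tau,a)$. Fix $M$ so large that well spread tuples exist for every $\tau\in\mathcal U$, and put
$$Z_j=Z^0_\tau+a_j,\qquad Z=Z_1\cup\dots\cup Z_M .$$

For each $\tau\in\mathcal U$, almost every $a$ satisfies two general position conditions.

- **(G1)** For every $I\subset\{1,\dots,M\}$, the sections $s_i(\cdot-a_j)$, with $i=1,2$ and $j\in I$, have independent differentials along their common zero set.
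- **(G2)** For $l\ne j$ and $i=1,2$, the section $s_i(\cdot-a_l)$ does not vanish identically on any component of $Z_j$.

For (G1), apply parametric transversality to the submersion $(x,a)\mapsto(x-a_j)_{j\in I}$. For (G2), test one point on each component of $Z^0_\tau$.

### 3.2. The proximity estimate

**Proposition 3.1.** *Let $\tau\in\mathcal U$, and suppose that $\Lambda=\Lambda_\tau$ is Diophantine. For almost every well spread $a$ there is $L_0$ with the following property.*

*Let $L\ge L_0$, and let $P\subset V$ be a complex $2$-plane. Let $\gamma(t)=x+tv+g(t)$, where $|v|=1$ and $g\colon D_L\to v^\perp$ is holomorphic with $g(0)=g'(0)=0$ and $|g'|\le1$. Then there is an index $\alpha$ for which (P1) holds with this $P$, and there are $j$, $t\in D_{L/2}$, $u\in\Omega$ and $\lambda\in\Lambda$ with*
$$|\gamma(t)-z_\alpha(u)-a_j-\lambda|\le6L^{-4/11}.$$

*Proof.* Let $\delta$ be a sufficiently small power of $1/2$. Put
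$$\ell=\delta^{-5/2},\qquad R=\delta^{-21/8},\qquad K_0=\delta^{-1/(100n)} .$$

**Step 1: reduction to finitely many curves.** A *model curve* is a polynomial map $\gamma(t)=x+tv+g(t)$ of degree at most $30$ such that:

- $x$ lies in a fixed bounded fundamental domain of $\Lambda$, and $|v|=1$;
- $g$ takes values in $v^\perp$, and $g(0)=g'(0)=0$;
- $|g'|\le2\delta^{1/8}$ on $D_R$.

Let $\gamma$ be as in the proposition, with $L\ge\delta^{-11/4}$. Then $g'=\sum_{i\ge1}c_it^i$ with $|c_i|\le L^{-i}$, and $R/L\le\delta^{1/8}$. Hence the Taylor polynomial of $\gamma$ of degree $30$ is a lattice translate of a model curve. On $D_R$ it differs from $\gamma$ by at most $R\sum_{i\ge30}\delta^{i/8}\le\delta$.

For the supremum norm on $D_R$, the model curves lie in a ball of radius $O(R)$ in a normed space of real dimension $62n$. They therefore contain a $\delta$-net $\mathcal N_\delta$ with
$$\#\mathcal N_\delta\lesssim(R/\delta)^{62n}\le\delta^{-225n}.\tag{9}$$
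In Steps 2–4 we fix a model curve $\gamma$.

**Step 2: resonant frequencies.** Call $k\in\Lambda^*$ *resonant* if $|k(v)|\le4\delta^{1/8}|k|$. Let $W_0$ be the real span of the resonant $k$ with $|k|\le K_0$. We claim that $W_0$ has codimension at least $4$.

Choose a basis $k_1,\dots,k_p$ of $W_0$ among these vectors. Then $H(W_0)\le K_0^{2n}$ and $|k_1\wedge\dots\wedge k_p|\gtrsim1$, where the exterior product is real. By Cramer's rule, a unit vector $\sum c_ik_i$ has $|c_i||k_i|\lesssim K_0^{2n}$. Thus $\theta(W_0,v)\lesssim K_0^{2n}\delta^{1/8}$.

If the codimension were at most $3$, we would also have $\theta(W_0,v)\gtrsim H(W_0)^{-3}\ge K_0^{-6n}$. This gives $\delta^{-1/8}\lesssim\delta^{-2/25}$, which is false for small $\delta$. The claim follows.

Choose a real subspace $W_\gamma\supset W_0$ of codimension $4$. Say that $\alpha$ *suits* $\gamma$ if $(v,P,W_\gamma)\in\mathcal T_\alpha$ for some $P$.

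**Step 3: a measure on the curve.** Let $t_0$ maximize $|g''|$ on $\overline{D_{R/2}}$. Since the degree is bounded, $|g'''|\lesssim|g''(t_0)|/R$ on $D_R$. As $\ell/R=\delta^{1/8}$ is small, Lemma 2.4 applies to $\gamma(t_0+\cdot)$ for every $K\in[1,1/\delta]$.

Let $\nu$ be the image, under $\zeta\mapsto\gamma(t_0+\ell\zeta)$, of a fixed smooth probability density compactly supported in $D_1$. Choose $\psi\in C_c^\infty(B)$ with $\psi\ge0$, $\hat\psi\ge0$, and $\hat\psi\ge1$ on the unit ball. For $K\ge1$, Poisson summation and Lemma 2.4 give
$$\begin{aligned}\sum_{k\in\Lambda^*,\,|k|\le K}|\hat\nu(k)|^2&\lesssim K^{2n}\iint\sum_{\lambda\in\Lambda}\psi(K(y-y'-\lambda))\,d\nu(y)\,d\nu(y')\\&\lesssim K^{2n}\min(K,\delta^{-1})^{-4-1/30}.\end{aligned}\tag{10}$$

If $k$ is not resonant, write $k(\gamma(t_0+\ell\zeta))=\text{const}+\ell k(v)\Phi(\zeta)$. Then $\Phi$ is holomorphic with $|\Phi'-1|\le\frac12$ on $D_4$, and $\ell|k(v)|\ge|k|/\delta$. Repeated integration by parts gives
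$$|\hat\nu(k)|\lesssim(\delta/|k|)^{2n+1}.\tag{11}$$

**Step 4: the second moment.** Suppose that $\alpha$ suits $\gamma$. Call $y\in A$ a *miss* if
$$\operatorname{dist}\big(\gamma(D_R),\,z_\alpha(\Omega)+y+\Lambda\big)\ge\delta .$$
We show that in some open ball $\mathcal B(\gamma,\alpha)\subset A$ of radius $\rho$, the set $E(\gamma,\alpha)$ of misses satisfies
$$|E(\gamma,\alpha)|\lesssim\delta^{1/(3000n)}.\tag{12}$$

Fix a probability density $\varphi\in C_c^\infty(B)$, and put $\varphi_\delta=\delta^{-2n}\varphi(\cdot/\delta)$. Define a smooth function on $A$ by
$$\begin{aligned}f(y)&=|A|\sum_{\lambda\in\Lambda}\iint\varphi_\delta(y+\lambda+z-x')\,d\nu(x')\,d\mu_\alpha(z)\\&=\sum_{k\in\Lambda^*}\hat\varphi(\delta k)\,\hat\nu(k)\,\overline{\hat\mu_\alpha(k)}\,\chi_k(y).\end{aligned}$$
It vanishes at every miss.

Let $f_0$ be the part of the Fourier series with $k$ resonant and $|k|\le K_0$. It is real and has mean $1$. Its frequencies lie in $W_\gamma$, so its Lipschitz constant is at most $1/(2\rho)$, by (6) and (8). Thus $f_0\ge\frac12$ on the ball $\mathcal B(\gamma,\alpha)$ of radius $\rho$ about a maximum point. Consequently
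$$|E(\gamma,\alpha)|\le4\|f-f_0\|_{L^2}^2 .$$

We estimate this norm by Parseval's identity. By (11), the nonresonant frequencies contribute $O(\delta)$. For small $\delta$, estimate (7) applies to all resonant frequencies. By (7), (10) and the rapid decay of $\hat\varphi$, those with $K/2<|k|\le K$ contribute
$$\lesssim(1+\delta K)^{-5}\,K^{-(2n-4)}\,K^{2n}\min(K,\delta^{-1})^{-4-1/30}\lesssim K^{-1/30}.$$
The sum over $K=2K_0,4K_0,\dots$ is $O(K_0^{-1/30})$. This proves (12).

**Step 5: random translations.** Call $a\in A^M$ *bad at scale $\delta$* if at least $M_0$ of its coordinates lie in a single set $E(\gamma,\alpha)$, where $\gamma\in\mathcal N_\delta$ and $\alpha$ suits $\gamma$. By (9) and (12), the bad tuples have measure
$$\lesssim\delta^{-225n+M_0/(3000n)}\le\delta .$$
By the Borel–Cantelli lemma, almost every $a$ is bad at only finitely many dyadic scales. Fix such an $a$ that is well spread.

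Given $\gamma$, $P$ and a large $L$, choose a dyadic $\delta$ with $L^{-4/11}\le\delta<2L^{-4/11}$. By Step 1, a lattice translate of some $\gamma_1\in\mathcal N_\delta$ is within $2\delta$ of $\gamma$ on $D_R\subset D_{L/2}$. Choose $\alpha$ with $(\gamma_1'(0),P,W_{\gamma_1})\in\mathcal T_\alpha$.

The ball $\mathcal B(\gamma_1,\alpha)$ contains at least $M_0$ of the $a_j$. Since $a$ is not bad at scale $\delta$, one of them is not a miss. This gives the required points, at distance less than $3\delta\le6L^{-4/11}$. ∎

## 4. Proof of Theorem A

Countably many neighbourhoods $\mathcal U$ cover $\mathfrak H_n$. By Lemma 2.2, it suffices to treat $\tau\in\mathcal U$ with $\Lambda_\tau$ Diophantine. Fix any $a$ satisfying (G1), (G2) and the conclusion of Proposition 3.1. Let $\tilde Z\subset V$ be the preimage of $Z$. Linear maps carry the operator norm.

**Lemma 4.1.** *There is $\varepsilon_0\in(0,\frac14)$ with the following property. Let $G\colon B\to V\setminus\tilde Z$ be holomorphic, and suppose that*
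$$\|\textstyle\bigwedge^pdG(x)-\bigwedge^pdG(0)\|\le\varepsilon_0\|\bigwedge^pdG(0)\|\qquad(x\in B,\ p=1,2).$$
*Then $|J_G(0)|\,(1+\|dG(0)\|)^{1/11}\lesssim1$.*

*Proof.* Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $dG(0)$. We may assume that $\sigma_n>0$ and that $\sigma_1$ is large. It suffices to prove
$$\sigma_2\lesssim\sigma_1^{-4/11}.\tag{13}$$
Indeed, since $n\ge4$, this gives $|J_G(0)|\le\sigma_1\sigma_2^{n-1}\lesssim\sigma_1^{-1/11}$.

Choose unitary coordinates on $B$ and an orthonormal basis $(v_i)$ of $V$ with $\partial_iG(0)=\sigma_iv_i$. Write $G=G(0)+\sum G_iv_i$, and restrict $G$ to the $(x_1,x_2)$-plane.

The map $x\mapsto(G_1(x)/\sigma_1,x_2)$ fixes $0$, and its differential is within $\varepsilon_0$ of the identity. It therefore has a holomorphic inverse on $D_{1/2}^2$. In the coordinates $t=G_1(x)$ and $w=\sigma_2x_2$, the restriction of $G$ becomes
$$\Sigma(t,w)=G(0)+tv_1+\sum_{i\ge2}g_i(t,w)v_i,\qquad(t,w)\in D_{\sigma_1/2}\times D_{\sigma_2/2}.$$
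The chain rule gives
$$\partial_tg_i=\frac{\partial_1G_i}{\partial_1G_1},\qquad\partial_wg_i=\frac{\partial_1G_1\,\partial_2G_i-\partial_2G_1\,\partial_1G_i}{\sigma_2\,\partial_1G_1}.$$
Since $\|\bigwedge^2dG(0)\|=\sigma_1\sigma_2$, the hypotheses yield
$$\partial_t\Sigma=v_1+O(\varepsilon_0),\qquad\partial_w\Sigma=v_2+O(\varepsilon_0),\qquad\partial_t\Sigma(0,0)=v_1 .$$

Apply Proposition 3.1 with $L=\sigma_1/2$, $\gamma=\Sigma(\cdot,0)$ and $P=\mathbb Cv_1+\mathbb Cv_2$. We obtain a map
$$\Phi(t,w,u)=\Sigma(t,w)-z_\alpha(u)-a_j-\lambda$$
and a point $p_0=(t_0,0,u_0)$, with $|t_0|<L/2$ and $u_0\in\Omega$, such that $|\Phi(p_0)|\le\delta:=6L^{-4/11}$. By (P1), the linear map
$$\mathsf T(t,w,\xi)=tv_1+wv_2-dz_\alpha(u_0)\xi$$
satisfies $\|\mathsf T^{-1}\|\le1/\varepsilon_1$.

Suppose that $\sigma_2>4\delta/\varepsilon_1$. Then $\Phi$ is defined on the closed ball of radius $2\delta/\varepsilon_1$ about $p_0$. On this ball,
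$$\|d\Phi-\mathsf T\|=O(\varepsilon_0)+O(\delta)\le\varepsilon_1/2,$$
provided that $\varepsilon_0$ is small and $\sigma_1$ is large. Hence $p\mapsto p-\mathsf T^{-1}\Phi(p)$ is a contraction of the ball into itself. Its fixed point is a zero of $\Phi$, so the image of $G$ meets $\tilde Z$. This contradiction proves (13). ∎

The next lemma shows that the oscillation hypothesis of Lemma 4.1 holds on balls that are, on average, not too small. We write $\operatorname{av}_r$ for the volume average over $B_r$.

**Lemma 4.2.** *Let $\frac12\le r<R\le1$ and $m\ge1$. Let $h$ be holomorphic near $\overline{B_R}$, with values in a fixed finite-dimensional normed space. Suppose that $\|h(0)\|\ge1$ and $\operatorname{av}_R\log^+\|h\|\le m$. Then there is a measurable function $\beta\colon B_r\to[0,R-r)$ such that*
$$\|h(y)-h(x)\|\le\varepsilon_0\|h(x)\|\quad\text{whenever }|y-x|<\beta(x),$$
*and*
$$\operatorname{av}_r\log\frac1\beta\lesssim\log\frac m{R-r}.$$

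*Proof.* Fix a Hermitian norm on the target, and choose an orthonormal basis in which all coordinates of $h(0)$ are equal. We may treat each coordinate separately, with a smaller constant in place of $\varepsilon_0$, and take the minimum of the resulting functions. So assume that $h$ is scalar and $|h(0)|\gtrsim1$.

Put $u=\log|h|$. The submean inequality gives $\int_{B_R}|u|\lesssim m$. Let
$$s=(R-r)/4,\qquad d(x)=\min\big(s,\operatorname{dist}(x,h^{-1}(0))\big).$$
The function $u$ is harmonic on the ball of radius $d(x)$ about $x$. On the concentric ball of half the radius, the interior gradient estimate gives
$$|dh/h|\lesssim|\nabla u|\lesssim m\,d(x)^{-2n-1}.$$
Thus $\beta=c\,d^{2n+1}/m$ has the first property, for a small constant $c>0$.

Integration against a cutoff function shows that the Riesz measure of $u$ has mass $O(m/s^2)$ on $B_{r+2s}$. If $x\in B_r$ and $d(x)<t\le s$, its mass on the ball of radius $2t$ about $x$ is $\gtrsim t^{2n-2}$. This is Lelong's lower bound for the area of a hypersurface. By Fubini's theorem,
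$$|\{x\in B_r:d(x)<t\}|\lesssim mt^2/s^2 .$$
Hence $\operatorname{av}_r(1/d)\lesssim m/s$. The second property follows from Jensen's inequality, since $m/(R-r)\ge2$. ∎

*Proof of Theorem A.* Lift $F$ to $V$. Replacing $F(x)$ by $F(x/2)$, we may assume that $F$ is holomorphic near $\overline B$. We may also assume that $|J_F(0)|\ge1$. Then $\|\bigwedge^pdF(0)\|\ge1$ for $1\le p\le n$. Put
$$T(r)=\operatorname{av}_r\log(1+\|dF\|).$$

Let $\frac12\le r<R\le1$. Apply Lemma 4.2 to $\bigwedge^pdF$ for $p=1,2,n$, with $m=1+nT(R)$. Let $\beta$ be the minimum of the three resulting functions.

For almost every $x\in B_r$ we have $\beta(x)>0$ and $J_F(x)\ne0$. By the case $p=n$, the Jacobian then has no zero within distance $\beta(x)$ of $x$. By the hypothesis on $F$, the map $G(y)=F(x+\beta(x)y)$ omits $\tilde Z$ on $B$. Lemma 4.1 gives
$$|J_F(x)|\,(1+\|dF(x)\|)^{1/11}\lesssim\beta(x)^{-n-1}.$$
Take logarithms and average over $B_r$. Since $\log|J_F|$ is subharmonic,
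$$\log|J_F(0)|+\tfrac1{11}T(r)\le C_2\log\frac{1+nT(R)}{R-r},\tag{14}$$
where $C_2$ is independent of $F$, $r$ and $R$.

The first term is nonnegative, and $\log(1+nT)=o(T)$ as $T\to\infty$. Hence
$$T(r)\le\tfrac12T(R)+C_3\log\frac1{R-r}.$$
Iterate this along the radii $1-2^{-i}$, $i\ge2$. Since $T$ is bounded on $[\frac12,1]$, we obtain
$$T(3/4)\le C_3\sum_{i\ge2}2^{2-i}(i+1)\log2 .$$
This bound does not depend on $F$. Now (14), with $r=\frac12$ and $R=\frac34$, bounds $|J_F(0)|$. ∎

## 5. Proofs of Theorems B, C and D

**Proposition 5.1.** *Let $A$ and $Z$ be as in Theorem A. Let $Y$ be a connected complex manifold, and let $\pi\colon Y\to A$ be a holomorphic map that is not a submersion at any point of $\pi^{-1}(Z)$.*

1. *Every holomorphic map $g\colon B\to Y$ satisfies $|J_{\pi\circ g}(0)|\le C$.*
2. *Let $U$ be a connected complex manifold and let $g\colon\mathbb C\times U\to Y$ be holomorphic. If $\pi\circ g$ has rank $n$ somewhere, then it is independent of the first variable.*
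3. *If $Y$ is projective and $\pi$ is surjective, then $Y$ is not dominable and fails the h-principle.*

*Proof.* (1) The map $\pi\circ g$ satisfies the hypothesis of Theorem A.

(2) Put $F=\pi\circ g$, and suppose that $\partial_tF\not\equiv0$. At a general point $(t_0,u_0)$, the differential $dF$ is surjective and $\partial_tF\ne0$. So there is a holomorphic map $\iota$ from the unit ball of $\mathbb C^{n-1}$ to $U$, with $\iota(0)=u_0$, such that $(t,y)\mapsto F(t_0+t,\iota(y))$ has nonzero Jacobian at $0$. Replacing $t$ by $ct$ and letting $c\to\infty$ contradicts (1).

(3) If $g\colon\mathbb C^N\to Y$ were a submersion somewhere, then $\pi\circ g$ would have rank $n$ somewhere. By (2), applied to each variable, it would also be constant. So $Y$ is not dominable.

Let $\overline Y$ be $Y$ with the conjugate complex structure. It is again projective. By Jouanolou's trick [CW, §3], there is a holomorphic fibre bundle $p\colon S\to\overline Y$ with fibre an affine space and with $S$ Stein. The map $p$ is a homotopy equivalence.

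Suppose that $p$, viewed as a continuous map to $Y$, is homotopic to a holomorphic map $g\colon S\to Y$. Put $F=\pi\circ g$. Let $\omega$ and $\omega_Y$ be Kähler forms on $A$ and $Y$. Since
$$\int_Y\pi^*\omega^n\wedge\omega_Y^{\dim Y-n}>0,$$
the class $F^*[\omega^n]=p^*\pi^*[\omega^n]$ is nonzero. Hence $F$ has rank $n$ on a dense open set.

By (2), applied in local trivializations of $p$, we have $F=F_1\circ p$ for a holomorphic map $F_1\colon\overline Y\to A$. Then $F_1^*=\pi^*$ on cohomology. Thus the nonzero holomorphic form $\pi^*dz_1$ on $Y$ is cohomologous to the antiholomorphic form $F_1^*dz_1$. This contradicts the Hodge decomposition. ∎

### Proof of Theorem B

The successive blow-up is
$$X=\{(x,([y_j:y_j'])_j)\in A\times(\mathbb P^1)^M:\ y_j\,s_2(x-a_j)=y'_j\,s_1(x-a_j)\text{ for all }j\}.\tag{15}$$
By (G1), the map $\pi$ is, locally over $A$, a product of copies of $\operatorname{Bl}_0\mathbb C^2\to\mathbb C^2$ and an identity map. So $X$ is smooth, and $d\pi$ is singular at every point over $Z$.

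The Kodaira dimension and specialness are birational invariants, and abelian varieties are special [C]. Assertion 1 follows from Proposition 5.1(1) and the definition of $\Psi_X$. Assertions 2 and 3 follow from Proposition 5.1(3). ∎

Consider the first of the $M$ blow-ups at which the Oka property is lost. It shows that *a single blow-up of a projective Oka manifold, along a smooth centre of codimension two, can fail to be Oka.*

### Proof of Theorem C

Keep $A$ and $Z$ as in §4. Let $\mathcal L$ be the tensor product of the translates of $\Theta^q$ by $a_1,\dots,a_M$, and let $\sigma$ be a nonzero section of $\mathcal L$. Put
$$S_i=\prod_{j=1}^Ms_i(\cdot-a_j)\in H^0(A,\mathcal L^2),\qquad i=1,2.$$
Let $Y$ be any smooth complex projective variety whose function field is that of the conic
$$x_0^2=(S_1/\sigma^2)\,x_1^2+(S_2/\sigma^2)\,x_2^2\tag{16}$$
over $\mathbb C(A)$. It has dimension $n+1$.

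Meromorphic maps from complex manifolds to tori are holomorphic, so we have a surjective morphism $\pi\colon Y\to A$. Its generic fibre is the conic (16), because a function field in one variable has a unique smooth projective model. Hence $Y$ is the conic bundle (16) over a dense Zariski open subset of $A$. A fibration with rationally connected general fibre over a special base has special total space [C, Theorem 3.26]. Thus $Y$ is special.

**Claim.** *The map $\pi$ has no meromorphic section over any open set that meets $Z$.*

Such an open set contains a general point of some $Z_j$. Trivialize $\mathcal L$ near that point. By (G1) and (G2), the functions $S_1,S_2$ are the first two members $y_1,y_2$ of a coordinate system there. After absorbing $\sigma$ and clearing denominators, a section would give convergent power series $x_0,x_1,x_2$, not all zero, with
$$x_0^2=y_1x_1^2+y_2x_2^2 .$$
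Consider the lexicographically lowest monomial of each of the three terms that is nonzero. Its exponents in $(y_1,y_2)$ are congruent modulo $2$ to $(0,0)$, $(1,0)$ and $(0,1)$, respectively. These monomials are distinct, so the lowest of them cannot cancel. This proves the claim.

In particular, $\pi$ is not a submersion at any point over $Z$. By Proposition 5.1(3), $Y$ fails the h-principle. This applies to every smooth projective model.

Now suppose that a meromorphic map $g\colon\mathbb C^N\dashrightarrow Y$ is a submersion somewhere. Then $F=\pi\circ g$ is holomorphic and has generic rank $n$. Restrict $g$ and $F$ to a general affine $n$-plane through a general point, so that $J_F\not\equiv0$.

Apply Theorem A to large dilations of $F$, centred at a point where $J_F\ne0$. We obtain a point $x$ with $F(x)\in Z$ and $J_F(x)\ne0$. Composing $g$ with the local inverse of $F$ gives a meromorphic section of $\pi$ near $F(x)$. This contradicts the claim.

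Finally, a compact Oka manifold bimeromorphic to $Y$ would be dominable, and would therefore provide such a map $g$. ∎

### Proof of Theorem D

We use two known results.

- In a holomorphic family of compact complex manifolds, the parameters of the Oka fibres form a $G_\delta$ set [L].
- Let $X$ be a connected complex $n$-fold. Suppose that each point $x$ outside a proper closed analytic subset has a neighbourhood $U$ and holomorphic maps $h_1,\dots,h_n\colon U\times\mathbb C\to X$ such that $h_i(y,0)=y$ and the vectors $\partial_th_i(x,0)$ span $T_xX$. Then $X$ is Oka [A1, Theorem 1.9 and Lemma 2.1].

Choose $a^0$ that is well spread and satisfies (G1) for $\tau_0$. Both conditions persist on a small ball $S\subset\mathcal U\times V^M$ about $(\tau_0,a^0)$. Equations (15) define a proper holomorphic submersion $\mathcal X\to S$ with projective fibres $X_{\tau,a}$. Let $O\subset S$ be the set of parameters with Oka fibre. It is a $G_\delta$ set, and hence measurable.

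By Lemma 2.2 and Proposition 3.1, for almost every $\tau$ the proof of Theorem B applies to almost every $a$ with $(\tau,a)\in S$. By Fubini's theorem, $O$ has measure zero.

Now suppose that $\tau$ has entries in $\mathbb Q(i)$. Such parameters are dense in $S$. The lattice $\Lambda_\tau$ is commensurable with $\mathbb Z[i]^n$, so each coordinate axis $\mathbb Ce_l$ maps onto an elliptic curve $E_l\subset A_\tau$. The set $Z'=\bigcup_l(Z+E_l)$ is analytic of dimension at most $n-1$. For $x\notin Z'$, the maps
$$h_l(x,t)=x+te_l,\qquad l=1,\dots,n,$$
take values in $A_\tau\setminus Z\subset X_{\tau,a}$, and their derivatives in $t$ span the tangent space. Hence $X_{\tau,a}$ is Oka, and $O$ is dense.

Both $O$ and its complement are therefore dense in $S$. Since the fibres are projective, $O$ is also the set of parameters with elliptic fibre [G, FL2]. ∎

## References

- [A1] S. An, Y.-H. Du, B. Guo, P.-C. Wang, S.-Y. Xie, *A local approximation characterization of Oka manifolds*, arXiv:2610.10475.
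- [A2] S. An, Y.-H. Du, B. Guo, P.-C. Wang, S.-Y. Xie, *Oka manifolds are ubiquitous*, arXiv:2610.10493.
- [Bl] H. F. Blichfeldt, *Notes on geometry of numbers*, Bull. Amer. Math. Soc. 27 (1921).
- [BL] G. Buzzard, S. Lu, *Algebraic surfaces holomorphically dominable by $\mathbb C^2$*, Invent. Math. 139 (2000).
- [C] F. Campana, *Orbifolds, special varieties and classification theory*, Ann. Inst. Fourier 54 (2004).
- [CW] F. Campana, J. Winkelmann, *On h-principle and specialness for complex projective manifolds*, arXiv:1210.7369.
- [D] T. Dedieu, *Intrinsic pseudo-volume forms for logarithmic pairs*, arXiv:0804.4811.
- [F] F. Forstnerič, *Stein Manifolds and Holomorphic Mappings*, 2nd ed., Springer, 2017.
- [FL1] F. Forstnerič, F. Lárusson, *Holomorphic flexibility properties of compact complex surfaces*, Int. Math. Res. Not. (2014).
- [FL2] F. Forstnerič, F. Lárusson, *Every projective Oka manifold is elliptic*, Math. Res. Lett. (2026).
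- [G] M. Gromov, *Oka's principle for holomorphic sections of elliptic bundles*, J. Amer. Math. Soc. 2 (1989).
- [GG] M. Green, P. Griffiths, *Two applications of algebraic geometry to entire holomorphic mappings*, The Chern Symposium 1979, Springer, 1980.
- [H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.
- [KH] *Kobayashi Hyperbolicity Conjecture*, arXiv:2612.13488.
- [KM] Y. Kusakabe, S. Matsumura, *Atiyah classes and ellipticity of Oka manifolds*, arXiv:2610.12175.
- [Ko] S. Kobayashi, *Intrinsic distances, measures and geometric function theory*, Bull. Amer. Math. Soc. 82 (1976).
- [Ku] Y. Kusakabe, *Elliptic characterization and localization of Oka manifolds*, Indiana Univ. Math. J. 70 (2021).
- [L] F. Lárusson, *Deformations of Oka manifolds*, Math. Z. 272 (2012).
- [MM] S. Mori, S. Mukai, *The uniruledness of the moduli space of curves of genus 11*, Lecture Notes in Math. 1016, Springer, 1983.
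- [O] OpenAI, *Every complex K3 surface is Oka*, preprint, September 2026, github.com/openai/math.
- [S] W. M. Schmidt, *Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height*, Duke Math. J. 35 (1968).
- [V] C. Voisin, *K-correspondences and intrinsic pseudovolume forms*, arXiv:math/0212110.
- [W] J. Winkelmann, *On Brody and entire curves*, Bull. Soc. Math. France 135 (2007).
- [XZ] S.-Y. Xie, S. Zhao, *Periods of Oka K3 surfaces are dense*, arXiv:2608.24392.
- [Y] S.-T. Yau, *Intrinsic measures of compact complex manifolds*, Math. Ann. 212 (1975).
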